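# Central limit theorem and maximum bias for the MCD estimators in high dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the minimum covariance determinant (MCD) estimators at the normal distribution when the dimension $k$ grows with the sample size $n$, and may be any fraction of the subsample size $h$. Throughout this range we prove that the location and shape estimators are asymptotically normal, and we find the limits of the extreme eigenvalues. The expansion in terms of the influence function holds if and only if $k/n\to0$. The chi-square cut-off for robust distances has the correct level if and only if $k^{3/2}/n\to0$. Finally, we determine the maximum bias to leading logarithmic order. The location estimator withstands $\log k/\log(h/(h-k))$ outliers, with sharp constant, which is of order $\log n$ when $k$ is proportional to $n$.

## 1. Introduction

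Let $X_1,\dots,X_n$ be a sample in $\mathbb R^k$, fix $0<\gamma<1$ and put $h=\lceil\gamma n\rceil$. For a subsample $S\subset\{1,\dots,n\}$ write
$$T_S=\frac1{|S|}\sum_{i\in S}X_i,\qquad C_S=\frac1{|S|}\sum_{i\in S}(X_i-T_S)(X_i-T_S)'.$$
The MCD estimators of Rousseeuw [19] are $\hat T=T_{\hat S}$ and $\hat C=C_{\hat S}$, where $\hat S$ minimizes $\det C_S$ over the subsamples of size $h$. They are a standard tool for robust estimation and outlier detection.

For fixed $k$ their distribution is well understood. Butler, Davies and Jhun [4] proved asymptotic normality of $\hat T$ at elliptical densities, and Croux and Haesbroeck [9] computed the influence function of $\hat C$. Cator and Lopuhaä [5, 6] proved a central limit theorem for both estimators at general distributions, together with the von Mises expansion, which writes the estimation error as an average of influence functions. They left the maximum bias curve as an open problem; for the univariate case see [10].

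These results are known to describe the MCD poorly unless $n$ is much larger than $k$. The covariance estimator needs correction factors fitted by simulation [16]. The robust distances flag too many regular observations [7, 12]. Tight clusters of outliers cause a bias that grows quickly with $k$ [1, 18]. Modified estimators have been designed for high dimensions [3, 17], but theory for the MCD itself, including the recent paper [13], keeps $k$ fixed. We know of no limit theorem for it with $k\to\infty$. The obstacle is that ellipsoids have about $k^2/2$ parameters, so the empirical process argument of [6] is unavailable once $k^2$ exceeds $n$.

We develop the theory at the normal distribution for $k/n\to c<\gamma$. The restriction is natural, since $\det C_S=0$ when $k\ge h$. The central limit theorem for location and shape holds in this whole range, although for $c>0$ the von Mises expansion is false. The robust distances lose their calibration much earlier, at $k\asymp n^{2/3}$. The fraction of outliers that the location estimator can tolerate is of order $(\log k)/k$, far below its breakdown point.

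The main tool is a bound on the metric entropy of the family of subsamples that nearly minimize the determinant. Perturbations of the data have been used to control near-optimal solutions of other random optimization problems, see Chatterjee and Ray [8]. Here we perturb only the lengths of the observations and use concavity of $\log\det$.

Section 2 fixes the setting, and Section 3 describes the nearly minimizing subsamples. Section 4 treats asymptotic normality and the influence function, Section 5 the robust distances, and Section 6 the maximum bias. The proofs are collected in the Appendix.

## 2. Definitions

The observations are independent $N(\mu,\Sigma)$. By affine equivariance we take $\mu=0$ and $\Sigma=I$. Throughout, $k=k_n$ satisfies
$$k/n\to c\in[0,\gamma),\qquad k\ge(\log n)^{20}. \tag{2.1}$$
We have not tried to optimize the exponent 20. The minimizer $\hat S$ is almost surely unique.

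Write $\ell=\log n$ and $R_i=\|X_i\|$, and put
$$M_S=\sum_{i\in S}X_iX_i',\qquad A_S=\frac{M_S}{|S|},\qquad W_S=|S|\,C_S,\qquad U(S)=\operatorname{Tr}A_S-k.$$
Let $S_0$ index the $h$ observations of smallest norm. This is the subsample one would choose if $\mu$ and $\Sigma$ were known.

Let $\Phi$ be the standard normal distribution function, $z_\gamma=\Phi^{-1}(\gamma)$ and $\varphi_\gamma=\Phi'(z_\gamma)$. Let $F_k$ be the $\chi^2_k$ distribution function, $q=F_k^{-1}(\gamma)$ and $\omega=F_{k+2}(q)/\gamma$. The MCD functional equals $(0,\omega I)$. Its influence functions are [5, 9]
$$\mathrm{IF}_T(x)=\frac{\mathbb 1\{\|x\|^2\le q\}}{F_{k+2}(q)}\,x,$$
$$\mathrm{IF}_C(x)=\frac{\omega\,\mathbb 1\{\|x\|^2\le q\}}{F_{k+4}(q)}\Big(xx'-\frac{\|x\|^2}kI\Big)+\Big(\mathbb 1\{\|x\|^2\le q\}\frac{\|x\|^2-q}{\gamma k}+\frac qk-\omega\Big)I.$$

The operator and Frobenius norms are $\|\cdot\|$ and $\|\cdot\|_F$. The letter $K$ denotes constants that do not depend on $n$. "With high probability" means with probability tending to one.

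## 3. Nearly minimizing subsamples

For $|S|=h$ let $\Lambda(S)=\log\det M_S$, and define
$$\mathcal N(s)=\{S:|S|=h,\ \Lambda(S)\le\min\Lambda+s\}.$$
Since
$$\Lambda(S)=\log\det W_S+\log(1+T_S'C_S^{-1}T_S), \tag{3.1}$$
the MCD subsample belongs to $\mathcal N(\hat T'\hat C^{-1}\hat T)$. We work with $\Lambda$ because it is unchanged when an observation changes sign.

**Proposition 3.1.** *With high probability the following holds for all $s\in[k/n,5\ell]$ and all $m>0$. If $N$ members of $\mathcal N(s)$ have pairwise symmetric differences of size at least $m$, then*
$$\log N\le \frac{E_s}{m},\qquad\text{where } E_s=\frac{K\ell^4n^2s}{\sqrt k}.$$
*In particular, $\log|\mathcal N(s)|=o_P(n)$ for fixed $s$.*

It follows that sums over these subsamples behave like sums over subsamples chosen in advance.

**Proposition 3.2.** *With high probability, for all $s\in[k/n,5\ell]$, $S\in\mathcal N(s)$ and $S^\circ\in\{\emptyset,S_0\}$,*
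$$\Bigg|\,\Big\|\sum_{i\in S}X_i-\sum_{i\in S^\circ}X_i\Big\|-\sqrt{k\,|S\triangle S^\circ|}\,\Bigg|\le K\Big(\sqrt{nk/\ell}+n\sqrt s\,\ell^{-3/2}\Big).$$
*Consequently $\hat S\in\mathcal N(Kk/n)$ with high probability, and*
$$\frac hk\|\hat T\|^2=1+o_P(1),\qquad \frac hk\|\hat T-T_{S_0}\|^2=\frac{|\hat S\triangle S_0|}h+o_P(1). \tag{3.2}$$

Whether $\hat S$ is close to $S_0$ depends on $c$.

**Proposition 3.3.**

(i) *If $c=0$, then $|\hat S\triangle S_0|=o_P(n)$ and*
$$\|A_{\hat S}-A_{S_0}\|_F+|U(\hat S)-U(S_0)|=o_P(k/\sqrt n).$$

(ii) *If $c>0$, then $U(\hat S)\ge-\sqrt{2k(1-c)}\,\varphi_\gamma/\gamma-o_P(\sqrt k)$, and $|\hat S\triangle S_0|\ge n/K$ with high probability.*

## 4. Asymptotic normality and influence function

Fix $d\ge1$, and let $H=H_n$ be any non-random $k\times d$ matrix with $H'H=I_d$. Put $\hat\tau=\operatorname{Tr}\hat C/k$. Let $Z_1\sim N(0,I_d)$. Let $Z_2$ be an independent symmetric $d\times d$ matrix whose entries on and above the diagonal are independent centered normals, with variance 2 on the diagonal and 1 elsewhere.

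**Theorem 4.1.** *For every $c\in[0,\gamma)$,*
$$\sqrt h\,\big(H'\hat T,\ H'\hat CH-\hat\tau I_d\big)\to(Z_1,Z_2)\quad\text{in distribution.}$$

For general $(\mu,\Sigma)$, require $H'\Sigma H=I_d$, replace $\hat T$ by $\hat T-\mu$, and put $\hat\tau=\operatorname{Tr}(\Sigma^{-1}\hat C)/k$. The scale $\hat\tau$ tends to one, and it cancels from correlations and variance ratios. For these quantities and for linear contrasts of the mean, the MCD has asymptotic efficiency $\gamma$, whatever the value of $c$.

One might expect that minimizing a determinant over exponentially many subsamples produces an abnormally small eigenvalue. It does not.

**Theorem 4.2.** *The smallest and largest eigenvalues of $\hat C$ converge in probability to $(1-\sqrt{c/\gamma})^2$ and $(1+\sqrt{c/\gamma})^2$. In particular, $\hat C$ is consistent in operator norm if and only if $c=0$.*

The next theorem gives the exact range of validity of the expansion in [6].

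**Theorem 4.3.**

(i) *If $c=0$, then $\hat\tau-\omega=o_P(n^{-1/2})$ and*
$$H'\hat T=\frac1n\sum_{i=1}^nH'\,\mathrm{IF}_T(X_i)+o_P(n^{-1/2}),$$
$$H'\hat CH-\omega I_d=\frac1n\sum_{i=1}^nH'\,\mathrm{IF}_C(X_i)H+o_P(n^{-1/2}).$$

(ii) *If $c>0$, both expansions are false, and*
$$\sqrt h\,(\hat\tau-\omega)\ge\varphi_\gamma\sqrt{\frac2{c\gamma}}\,\big(1-\sqrt{1-c}\big)-o_P(1).$$

So for $c>0$ the classical consistency factor $1/\omega$ leaves a bias at least as large in order as the standard error. We do not determine its exact size.

## 5. Robust distances

Let $D_i^2(S)=(X_i-T_S)'C_S^{-1}(X_i-T_S)$. These distances have an approximation that holds for all subsamples at once.

**Proposition 5.1.** *Fix $\gamma_0\in(c,\gamma]$. With high probability, every $S$ with $|S|\ge\gamma_0n$ satisfies*
$$\frac1n\sum_{i=1}^n\Big|D_i^2(S)-R_i^2+U(S)-\mathbb 1\{i\notin S\}\frac{k^2}{|S|-k}\Big|\le K\Big(1+\frac k{\sqrt n}\Big).$$

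The usual rule at level $\beta$ flags $X_i$ as an outlier when $\omega D_i^2(\hat S)>F_k^{-1}(1-\beta)$. Let $\hat\beta_n$ be the fraction of the sample that is flagged.

**Theorem 5.1.** *Let $0<\beta<1-\gamma$ and suppose that $k^{3/2}/n\to\kappa$. If $\kappa<\infty$, then*
$$\hat\beta_n\to\min\Big\{1-\gamma,\ \Phi\Big(\Phi^{-1}(\beta)+\frac{\kappa}{\sqrt2\,\gamma}\Big)\Big\}\quad\text{in probability.}$$
*If $\kappa=\infty$, all but $o_P(n)$ of the observations outside $\hat S$ are flagged.*

Thus $\hat\beta_n\to\beta$ if and only if $\kappa=0$. When $\kappa=\infty$, reweighting with this rule recovers almost none of the trimmed observations. The shift $k^2/(h-k)$ agrees with the observation of Hardin and Rocke [12] that trimmed points behave as if they were independent of the estimate.

The same threshold governs the concentration step of the FAST-MCD algorithm [20]. This step replaces $S$ by the set $S^+$ of the $h$ indices with smallest $D_i(S)$.

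**Corollary 5.1.** *If $\kappa=0$, then $\max_{|S|=h}|S^+\triangle S_0|=o_P(n)$. If $\kappa=\infty$, then $\max_{|S|=h}|S^+\triangle S|=o_P(n)$.*

## 6. Maximum bias

Fix $0<\varepsilon<\min(1-\gamma,\gamma-c)$ and let $1\le m=m_n\le\varepsilon n$. Consider all samples obtained by replacing $m$ observations by arbitrary points, and all MCD estimators $(T^*,C^*)$ of these samples. Define
$$B_T=\sup\|T^*\|,\qquad B_C=\sup\|C^*\|,\qquad G_m=\sum_{r=h-m}^{h-1}\log\frac r{r-k}.$$
Note that $G_m\asymp mk/n$.

**Theorem 6.1.** *If $mk/n\to\infty$, then*
$$\log B_C=G_m+o_P(G_m),\qquad \log(1+B_T^2)=(G_m-\log k)_++o_P(G_m).$$
*Both are attained, to this order, by placing all $m$ outliers at one point.*

For example, if $c=0$ and $m=\lfloor\varepsilon n\rfloor$, then
$$\frac1k\log B_T\to\frac12\log\frac{\gamma}{\gamma-\varepsilon}\quad\text{in probability.}$$
That point masses are harmful in high dimensions was seen in [1, 18]. The theorem gives the rate, and shows that no other contamination has a larger one. It does not give the exact curve for fixed $k$.

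For the location estimator there is a sharp transition.

**Theorem 6.2.** *Let $m_*=\log k/\log(h/(h-k))$ and fix $\eta\in(0,1)$.*

(i) *If $m\le(1-\eta)m_*$, then $\sup\big|\,\|T^*\|-\sqrt{k/h}\,\big|\to0$ in probability.*

(ii) *If $m\ge(1+\eta)m_*$, then $B_T\ge k^{\eta/3}$ with high probability.*

By (3.2), $\sqrt{k/h}$ is the error without contamination. The critical fraction $m_*/n$ is asymptotic to $\gamma(\log k)/k$ when $c=0$. This exceeds the bound $1/(k+1)$ on the breakdown point of monotone $M$-estimators [14] by only a logarithmic factor.

## Appendix

### A.1. Uniform bounds over subsamples

Let $X$ be the $n\times k$ data matrix and $X_V$ the submatrix with rows in $V$. Put $\nu=k/\sqrt n$. Fix $\gamma_0\in(c,\gamma]$, taking $\gamma_0=\gamma-\varepsilon$ for Section 6, and define
$$\Omega=1+\|X\|^2/n+\max_{|S|\ge\gamma_0n}n\|W_S^{-1}\|.$$
Since $M_S\ge W_S$, the quantities $\|T_S\|^2$, $\|A_S^{\pm1}\|$ and $\|C_S^{\pm1}\|$ are at most $K\Omega$ for all these $S$.

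We use the Maurey–Pisier inequality [15]: for locally Lipschitz $F$ and $p\ge2$,
$$\|F(X)-\mathbb EF(X)\|_{L^p}\le K\sqrt p\,\big\|\,|\nabla F(X)|\,\big\|_{L^p}. \tag{A.1}$$
Its proof integrates along a random arc. It therefore also applies when $F$ is singular where some $M_S$ loses rank, because the arc almost surely avoids this algebraic set of codimension at least two.

For a family of at most $K^n$ random variables, write $Y\preceq b$ if $\|Y\|_{L^p}\le Kb$ for some $p\in[n/K,n]$, uniformly over the family. The bound $b$ may depend on the member. We use three rules.

- Such bounds may be multiplied, by Hölder's inequality.
- If $Y\preceq b$, then $\max|Y|/b\preceq1$, because $\|\max_{j\le N}|Y_j|\|_{L^p}\le N^{1/p}\max_j\|Y_j\|_{L^p}$. Hence $|Y|\le Kb$ for all members simultaneously, with probability at least $1-4^{-n}$.
- If $|\nabla F|\preceq b$, then $F-\mathbb EF\preceq\sqrt n\,b$, by (A.1).

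**Lemma A.1.**

(i) *We have $\Omega\preceq1$, and $\|M_V-|V|I\|_F-\sqrt{|V|k(k+1)}\preceq n$ for all $V$.*

(ii) *With high probability, $\max_i|R_i^2-k|\le K\sqrt{k\ell}$, $\sum_i(R_i^2-k)^2\le3nk$, and for all $V$ of any size $m\ge1$,*
$$\|X_V\|^2\le K\big(k+m\log(en/m)\big),\qquad\|M_V-mI\|_F\le K(k\sqrt m+m\ell).$$

(iii) *With high probability, every $S$ of size $h$ with $\delta=|S\setminus S_0|/n\ge2\sqrt{\ell/n}$ satisfies $U(S)-U(S_0)\ge\delta^2\sqrt k/K$.*

(iv) *We have $k(\omega-1)=-\sqrt{2k}\,(\varphi_\gamma/\gamma+o(1))$ and $U(S_0)=k(\omega-1)+O_P(\sqrt{k/n})$.*

**Proof.** A standard Gaussian $r\times k$ matrix $Y$ satisfies
$$\mathbb P(\|Y\|>\sqrt r+\sqrt k+t)\le e^{-t^2/2}.$$
For $r\ge k+4$ and $t\ge1$ it also satisfies [11, Proposition 10.4]
$$\mathbb P\Big(\|(Y'Y)^{-1}\|^{1/2}>\frac{e\sqrt r\,t}{r-k+1}\Big)\le t^{-(r-k+1)}.$$
Since $W_S$ is Wishart with $|S|-1$ degrees of freedom, $\Omega\preceq1$.

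The function $F=\|M_V-mI\|_F$, with $m=|V|$, has $\mathbb EF^2=mk(k+1)$ and $|\nabla F|\le2\|X_V\|$. This gives the rest of (i). Taking $p=m\ell$ in (A.1) gives $\|F\|_{L^p}\le K(k\sqrt m+m\ell)$. Markov's inequality and a union bound over the $n^m$ sets then give the last bound in (ii). The other bounds in (ii) follow from the tail bound for $\|Y\|$, chi-square tails and Chebyshev's inequality.

The variables $\zeta_i=(R_i^2-k)/\sqrt{2k}$ have a density bounded by $K$. By the Dvoretzky–Kiefer–Wolfowitz inequality, with high probability every interval of length $t$ contains at most $Knt+\sqrt{n\ell}$ of them. If $\zeta_{(h)}$ is the $h$th smallest, then
$$U(S)-U(S_0)=\frac{\sqrt{2k}}h\sum_{i\in S\triangle S_0}|\zeta_i-\zeta_{(h)}|.$$
At least half of these $2\delta n$ terms exceed $\delta/K$, which proves (iii).

For (iv), note that $k(\omega-1)=\sqrt{2k}\,\mathbb E[\zeta_1\mid R_1^2\le q]$, and that $\zeta_1$ has variance one and is asymptotically standard normal. The sets $S_0$ and $\{i:R_i^2\le q\}$ differ in $O_P(\sqrt n)$ indices, on which the $\zeta_i$ are uniformly $O_P(1)$. ∎

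By (ii) and the Cauchy–Schwarz inequality, $|U(S)|\le K\sqrt k$ for all $|S|\ge\gamma_0n$, with high probability.

### A.2. Proofs for nearly minimizing subsamples (Section 3)

**Proof of Proposition 3.1.** Write $X_i=R_i\theta_i$. Let $Y_i$ be independent $N(0,I)$ vectors, fix $0<\eta\le1/2$, and set
$$\tilde R_i=\big\|\sqrt{1-\eta^2}\,X_i+\eta Y_i\big\|,\qquad\tilde X_i=\tilde R_i\theta_i.$$
The variable $\tilde R_i$ has the law of $R_i$ and is independent of $\theta_i$. So $\tilde X$ has the law of $X$. Moreover,
$$\tilde R_i^2-R_i^2=2\eta\sqrt{1-\eta^2}\,R_i\xi_i+\eta^2(\|Y_i\|^2-R_i^2),$$
where the $\xi_i=\theta_i'Y_i$ are independent standard normals, independent of $X$.

Put $a_i(S)=\mathbb 1\{i\in S\}\,\theta_i'M_S^{-1}\theta_i$, so that $a_i(S)\le\Omega/n$. Let $\tilde\Lambda$ be computed from $\tilde X$. Concavity of $\log\det$ gives
$$\tilde\Lambda(S)\le\Lambda(S)+\sum_i(\tilde R_i^2-R_i^2)\,a_i(S).$$
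Minimize over $\mathcal N(s)$ and take expectations. Since $\mathbb E\min\tilde\Lambda=\mathbb E\min\Lambda$, we obtain
$$2\eta\sqrt{1-\eta^2}\;\mathbb Ew(s)\le s+K\eta^2\sqrt k,\qquad w(s)=\mathbb E_\xi\max_{S\in\mathcal N(s)}\sum_i\xi_iR_ia_i(S)\ge0.$$
The choice $\eta^2=s/\sqrt k$ yields $\mathbb Ew(s)\le Ks^{1/2}k^{1/4}$.

Apply Markov's inequality at the $O(\ell)$ values $s=2^jk/n\le10\ell$, and use that $w$ is increasing. With high probability, $w(s)\le K\ell^2s^{1/2}k^{1/4}$ on the whole range.

With high probability we also have $R_ia_i(S)\ge\sqrt k/(Kn)$ for $i\in S$, while $a_i(S)=0$ for $i\notin S$. So the $N$ vectors $(R_ia_i(S))_i$ are at mutual distance at least $\sqrt{km}/(Kn)$. Sudakov's minoration [22, Theorem 7.4.1] gives
$$w(s)\ge\frac{\sqrt{km\log N}}{Kn},$$
which is the first claim. For the second, take a maximal separated family with $m=n/\ell^2$. Then $\log|\mathcal N(s)|\le E_s/m+(m+1)\ell=o(n)$ by (2.1). ∎

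**Proof of Proposition 3.2.** It suffices to treat the values $s=2^jk/n$. Condition on the matrices $X_iX_i'$. They determine $\mathcal N(s)$, $S_0$, the $R_i$ and the norms $\|X_V\|$, and they leave the signs of the $X_i$ independent and uniform. By the Hanson–Wright inequality [21, Theorem 2.1], for any $V$, any fixed choice of $\pm$ and any $t\ge1$,
$$\Bigg|\,\Big\|\sum_{i\in V}\pm X_i\Big\|-\Big(\sum_{i\in V}R_i^2\Big)^{1/2}\Bigg|\le K\|X_V\|\sqrt t \tag{A.2}$$
with conditional probability at least $1-2e^{-t}$.

Let $m_j=2^jk/\ell$ for $0\le j\le J$, where $J$ is the largest integer with $m_J\le n/\ell$. Let $\mathcal M_j$ be a maximal $m_j$-separated subset of $\mathcal N(s)$, so that $\log|\mathcal M_j|\le E_s/m_j$. Link every member of $\mathcal M_j$ to a member of $\mathcal M_{j+1}$ within distance $m_{j+1}$. Link every $S\in\mathcal N(s)$ to a member of $\mathcal M_0$ within distance $m_0$.

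Across the first link, $\sum_{i\in S}X_i$ changes in norm by at most $\sqrt{m_0}\,\|X_V\|\le Kk/\sqrt\ell$, where $V$ is the symmetric difference. For the links out of $\mathcal M_j$, use Lemma A.1(ii) and (A.2) with $t=E_s/m_j+\ell$. Except with probability $2/n$, each of them changes the sum by a vector of norm at most
$$K\sqrt{km_j}+K\sqrt{m_j\ell}\,\sqrt{E_s/m_j+\ell}.$$
Summing over $j$, all links together contribute at most $K(\sqrt{nk/\ell}+\ell^{3/2}\sqrt{E_s})$.

The chain ends at some $S'\in\mathcal M_J$ with $|S\triangle S'|\le2n/\ell$. Apply (A.2) to $V=S'\triangle S^\circ$ with $t=E_s/m_J+\ell$ and $\|X_V\|\le K\sqrt n$. The error is at most $K(\sqrt{\ell E_s}+\sqrt{n\ell})$. Replacing $\sum_{i\in V}R_i^2$ by $k|S\triangle S^\circ|$ costs at most $K\sqrt{nk/\ell}$.

There are $O(\ell^2)$ pairs $(s,j)$, and $\ell^{3/2}\sqrt{E_s}\le Kn\sqrt s\,\ell^{-3/2}$ by (2.1). This proves the inequality.

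By (3.1), we may apply it to $\hat S$ with $s=\max(k/n,K\|\hat T\|^2)\le K$. For $S^\circ=\emptyset$ this gives
$$\big|\,\|\hat T\|-\sqrt{k/h}\,\big|\le o(1)\big(\sqrt{k/h}+\|\hat T\|\big).$$
The first part of (3.2) follows, and hence $\hat S\in\mathcal N(Kk/n)$. Taking $S^\circ=S_0$ gives the second part. ∎

**Proof of Proposition 3.3(i).** Put
$$\delta=|\hat S\setminus S_0|/n,\qquad \Delta=A_{\hat S}-A_{S_0},\qquad u=\operatorname{Tr}\Delta=U(\hat S)-U(S_0)\ge0.$$
By Proposition 3.2, with high probability
$$\log\det A_{\hat S}\le\log\det A_{S_0}+Kk/n. \tag{A.3}$$
Passing to subsequences, we may distinguish two cases.

*Case 1: $k>n^{0.55}$.* Here $\nu\to\infty$. Let $Q(S)=\log\det A_S-U(S)$. Its gradient with respect to $X_i$ is $(2/h)\mathbb 1\{i\in S\}(A_S^{-1}-I)X_i$.

Take non-random $S,S'$ of size $h$, and let $V=S\setminus S'$ have size $tn$. Lemma A.1(i) gives
$$\|A_S-I\|_F\preceq\nu,\qquad\|A_S-A_{S'}\|_F\preceq\sqrt t\,\nu+1,$$
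$$\|X_V(A_S-I)\|_F^2\le|V|\,\|A_S-I\|_F^2+\|M_V-|V|I\|_F\,\|A_S-I\|\,\|A_S-I\|_F\preceq k^2(\sqrt t+\nu^{-1}).$$
The same holds with $S$ and $S'$ interchanged. Treating the rows in $S\cap S'$, $S\setminus S'$ and $S'\setminus S$ separately, we find
$$|\nabla(Q(S)-Q(S'))|\preceq n^{-1/2}\,\nu\,(t^{1/4}+\nu^{-1/2}).$$
The difference $Q(S)-Q(S')$ has mean zero, so it is $\preceq\nu(t^{1/4}+\nu^{-1/2})$. This holds for all pairs simultaneously, and (A.3) gives
$$u\le K\nu(\delta^{1/4}+\nu^{-1/2}).$$
Since $c=0$, we have $\nu=o(\sqrt k)$, and Lemma A.1(iii) shows that $\delta=o_P(1)$. Therefore $u=o_P(\nu)$ and $\|\Delta\|_F\le K(\sqrt\delta\,\nu+1)=o_P(\nu)$.

*Case 2: $k\le n^{0.55}$.* Let $\tau_0=\operatorname{Tr}A_{S_0}/k=1+o_P(1)$ and $B_0=A_{S_0}-\tau_0I$. Given the norms, the directions $\theta_i$ are independent and uniform. A second moment computation gives $\|B_0\|_F=O_P(\nu)$.

By concavity and (A.3), $\operatorname{Tr}(A_{\hat S}^{-1}\Delta)\le Kk/n$. Also,
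$$\|A_{\hat S}^{-1}-I/\tau_0\|_F\le K(\|B_0\|_F+\|\Delta\|_F),\qquad\|\Delta\|_F\le K(\sqrt\delta\,\nu+\delta\ell),$$
the latter by Lemma A.1(ii). Hence
$$u\le O_P(1)\big(\sqrt\delta\,\nu^2+\delta\ell\nu+\delta^2\ell^2+k/n\big).$$
Combine this with Lemma A.1(iii). The term $\delta^2\ell^2$ is absorbed because $\ell^2=o(\sqrt k)$, and we get
$$\delta=O_P\big(kn^{-2/3}+\ell\sqrt{k/n}\big).$$
It follows that $\delta\ell$, $\delta\ell/\nu$ and $\sqrt\delta\,\nu$ are all $o_P(1)$. Hence $\|\Delta\|_F$ and $u$ are $o_P(\nu)$. ∎

**Proof of Proposition 3.3(ii).** Let $M=X'X$ and $O=XM^{-1/2}$. These matrices are independent, and $\hat S$ is a function of $O$ by affine invariance. Now
$$\sum_{i\in\hat S}R_i^2=\operatorname{Tr}(MO_{\hat S}'O_{\hat S}).$$
Given $O$, this has mean $n\sum_{i\in\hat S}\pi_i$, where $\pi_i=X_i'M^{-1}X_i$, and variance at most $2nk$. With $y_i=(n\pi_i-k)/\sqrt{2k}$, it follows that for every real $t$,
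$$U(\hat S)=\frac{\sqrt{2k}}h\sum_{i\in\hat S}y_i+O_P(1)\ge\sqrt{2k}\Big(t-\frac1h\sum_{i=1}^n(t-y_i)_+\Big)+O_P(1).$$
Each $\pi_i$ is $\mathrm{Beta}(k/2,(n-k)/2)$. So $y_i$ has bounded variance and converges in law to $N(0,1-c)$. The gradient of $\sum_ib_i\pi_i$ has norm at most $2\max_i|b_i|\,(\operatorname{Tr}M^{-1})^{1/2}$. By (A.1), $n^{-1}\sum_i(t-y_i)_+$ therefore has variance $O(1/k)$. For $t=\sqrt{1-c}\,z_\gamma$ its mean tends to $\sqrt{1-c}\,(\gamma z_\gamma+\varphi_\gamma)$. This proves the first claim.

By Lemma A.1(iv), $U(\hat S)-U(S_0)\ge\sqrt k/K$ with high probability. By the Cauchy–Schwarz inequality, the same difference is at most $K\sqrt{k|\hat S\triangle S_0|/n}$. This proves the second claim. ∎

### A.3. Proofs of asymptotic normality (Section 4)

The law of the data is invariant under rotations, which leave $\hat S$ and $S_0$ unchanged. So we may replace $H$ by $Y(Y'Y)^{-1/2}$, where $Y$ is an independent standard Gaussian $k\times d$ matrix. For a vector $v$ and a symmetric matrix $B$ with trace zero,
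$$\mathbb E_Y\|H'v\|^2=d\|v\|^2/k,\qquad\mathbb E_Y\|H'BH\|_F^2\le K\|B\|_F^2/k^2. \tag{A.4}$$

Let $B_0$ be the trace-free part of $A_{S_0}$. We first claim that, for every $c$,
$$\frac1n\sum_i\big(H'\mathrm{IF}_T(X_i),\,H'\mathrm{IF}_C(X_i)H\big)=(H'T_{S_0},\,H'B_0H)+o_P(n^{-1/2}). \tag{A.5}$$
Indeed, $F_{k+2}(q)$ and $F_{k+4}(q)$ tend to $\gamma$, and $\omega\to1$. The last term of $\mathrm{IF}_C$ is centered with variance $O(1/k)$. Given the norms, the terms $H'X_i$ and $H'X_iX_i'H-R_i^2I_d/k$ are independent over $i$ and centered, with bounded variance. Finally, $S_0$ differs from $\{i:R_i^2\le q\}$ in $O_P(\sqrt n)$ indices. This proves (A.5). By Lyapunov's theorem, $\sqrt h$ times its left side converges to $(Z_1,Z_2)$.

Lemma A.1(iv) and (3.2) also give
$$\hat\tau-\omega=\frac{U(\hat S)-U(S_0)}k+o_P(n^{-1/2}). \tag{A.6}$$

**Proof of Theorems 4.1 and 4.3 for $c=0$.** By (3.2) and Proposition 3.3(i),
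$$\|\hat T-T_{S_0}\|^2=o_P(k/n),\qquad\|\hat C-\hat\tau I-B_0\|_F=o_P(\nu).$$
Now apply (A.4), (A.5) and (A.6). ∎

**Proof of Theorems 4.1 and 4.3 for $c>0$.** Let $B=\hat C-\hat\tau I$. By Lemma A.1(i), and since $|U(\hat S)|\le K\sqrt k$, with high probability $\|B\|\le K$ and $\|B\|_F=k/\sqrt h+O(1)$. Since $Y'Y/k\to I_d$, it suffices to find the limit law of
$$\sqrt{h/k}\;t'Y'\hat T+(\sqrt h/k)\operatorname{Tr}(\Theta Y'BY)$$
for a fixed vector $t$ and a fixed symmetric matrix $\Theta$.

Condition on the data and diagonalize $B$ and $\Theta$. The expression becomes $\sum_j\{a_jg_j+b_j(g_j^2-1)\}$ with independent standard normals $g_j$. In probability,
$$\max_j|b_j|\to0,\qquad\sum_jb_j^2\to\|\Theta\|_F^2,\qquad\sum_ja_j^2\to\|t\|^2,$$
the last by (3.2). Its characteristic function at 1 is
$$\prod_j(1-2ib_j)^{-1/2}\exp\Big(-ib_j-\frac{a_j^2}{2(1-2ib_j)}\Big)\to\exp\big(-\|t\|^2/2-\|\Theta\|_F^2\big).$$
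This proves Theorem 4.1.

The bound on $\hat\tau-\omega$ follows from (A.6), Proposition 3.3(ii) and Lemma A.1(iv). Together with Theorem 4.1, it shows that $\sqrt h(H'\hat CH-\omega I_d)$ does not converge to $Z_2$. So the second expansion is false.

By (3.2) and Proposition 3.3(ii), $h\|\hat T-T_{S_0}\|^2/k\ge1/K$ with high probability. The vector $\hat T-T_{S_0}$ is spherically symmetric, so $\sqrt h\,H'(\hat T-T_{S_0})$ does not tend to zero. By (A.5), the first expansion is false. ∎

**Proof of Theorem 4.2.** Let $c=0$. By Lemma A.1(ii) and Proposition 3.3(i), $\|A_{\hat S}-A_{S_0}\|=o_P(1)$. By (3.2), $\|\hat T\|=o_P(1)$. Replacing the norms $R_i$ by independent copies multiplies each $X_iX_i'$ by a factor that is uniformly $1+o_P(1)$. It turns the $h$ observations indexed by $S_0$ into a standard normal sample. Hence $\|A_{S_0}-I\|=o_P(1)$.

Now let $c>0$. Put $\alpha=c/\gamma$ and $\lambda_\pm=(1\pm\sqrt\alpha)^2$, and let $\mu_\alpha$ be the Marchenko–Pastur law on $[\lambda_-,\lambda_+]$. For Lipschitz $f$, the gradient of $k^{-1}\operatorname{Tr}f(C_S)$ is $\preceq1/n$. So the spectral distribution of $C_S$ converges to $\mu_\alpha$ in probability, uniformly over $|S|=h$. It remains to exclude eigenvalues outside $[\lambda_--\eta,\lambda_++\eta]$, for fixed $\eta>0$.

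*Step 1: removing one direction.* Choose $K_0$ with $\mathbb P(\Omega>K_0)\le4^{-n}$. On $\{\Omega\le K_0\}$ all the spectra lie in a fixed compact interval $I_0\subset(0,\infty)$.

For a unit vector $v$, define $\Lambda_v$ and $\mathcal N_v$ from the data projected onto $v^\perp$. On $\{\Omega\le K_0\}$,
$$\Lambda(S)-\Lambda_v(S)=-\log(v'M_S^{-1}v)=\log n+O(1),$$
uniformly in $S$ and $v$. So there is $K_1\ge1$ such that on this event $\hat S\in\mathcal N(K_1)$, and for all $s$ and $v$,
$$\mathcal N(s)\subset\mathcal N_v(s+K_1),\qquad\mathcal N_v(s)\subset\mathcal N(s+K_1). \tag{A.7}$$

*Step 2: a fixed subsample.* Fix $S$. The centered rows of $X_S$ form a standard Gaussian $(h-1)\times k$ matrix in suitable coordinates. List the eigenvalues $\lambda_j$ of $C_S$, with eigenvectors $v_j$, in uniformly random order. Condition on $T_S$, the rows outside $S$, all singular vectors of this Gaussian matrix, and $\lambda_2,\dots,\lambda_k$. This determines $\Lambda_{v_1}$. By the formula for the Wishart eigenvalue density, $\lambda_1$ has conditional density proportional to $e^{h\Psi_n}$, where
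$$\Psi_n(\lambda)=\frac{h-k-2}{2h}\log\lambda-\frac\lambda2+\frac1h\sum_{j\ge2}\log|\lambda-\lambda_j|.$$

We bound this density in the usual way for extreme eigenvalues [2]. Let
$$\Psi(\lambda)=\frac{1-\alpha}2\log\lambda-\frac\lambda2+\alpha\int\log|\lambda-x|\,\mu_\alpha(dx).$$
This continuous function is constant on $[\lambda_-,\lambda_+]$. Outside that interval it decreases away from it, with slope of absolute value $\sqrt{(\lambda-\lambda_-)(\lambda-\lambda_+)}/(2\lambda)$.

Suppose that $\lambda_2,\dots,\lambda_k\in I_0$ and that their empirical distribution tends to $\mu_\alpha$. Truncating the logarithm gives $\Psi_n\le\Psi+o(1)$ uniformly on $I_0$. Jensen's inequality on $[\lambda_-,\lambda_+]$ gives $\int e^{h\Psi_n}\ge e^{h\Psi(\lambda_+)-o(n)}$. Hence there are $\delta,\delta'>0$ with the following property. If that empirical distribution is within $\delta'$ of $\mu_\alpha$ in the Lévy metric, then the conditional probability of $\lambda_1\in I_0\setminus[\lambda_--\eta,\lambda_++\eta]$ is at most $e^{-2\delta n}$.

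*Step 3: counting.* Let $\mathcal E_S$ be the event that these conditions on $\lambda_2,\dots,\lambda_k$ hold, that $S\in\mathcal N_{v_1}(2K_1)$, and that $|\mathcal N_{v_1}(4K_1)|\le e^{\delta n}$. It is determined by the conditioning variables.

On $\{\Omega\le K_0\}$, the event $\mathcal E_S$ and (A.7) imply $S\in\mathcal N(3K_1)$ and $|\mathcal N(3K_1)|\le e^{\delta n}$. Therefore
$$\sum_S\mathbb P(\mathcal E_S)\le e^{\delta n}+2^n4^{-n}.$$
By Proposition 3.1 and (A.7), with high probability $\mathcal E_{\hat S}$ holds for every ordering. An outlying eigenvalue of $\hat C$ is listed first with probability at least $1/k$. So the probability that one exists is at most $ke^{-2\delta n}(e^{\delta n}+1)+o(1)\to0$. ∎

### A.4. Proofs for the robust distances (Section 5)

**Proof of Proposition 5.1.** Write $r=|S|$ and $A=A_S$. We have $C_S^{-1}=A^{-1}+ww'$ with $\|w\|^2\le\|C_S^{-1}\|$. So
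$$D_i^2(S)-X_i'A^{-1}X_i=(w'X_i)^2-2T_S'C_S^{-1}X_i+T_S'C_S^{-1}T_S,$$
and the average over $i$ of its absolute value is $\preceq1$.

For $V\subset S$ or $V\subset S^c$, put $P=M_V/r$, $v=|V|/r$ and
$$F=\frac1r\sum_{i\in V}\big(X_i'A^{-1}X_i-R_i^2+U(S)\big)=\operatorname{Tr}\big((A^{-1}-I)P\big)+v(\operatorname{Tr}A-k).$$
If $V\subset S$, then $\mathbb EF=0$, because $\sum_{i\in S}X_i'A^{-1}X_i=rk$. If $V\subset S^c$, the inverse Wishart mean gives
$$\mathbb EF=\frac{vk(k+1)}{r-k-1}=\frac{vk^2}{r-k}+O(1).$$
The gradient of $F$ with respect to $X_i$ is
$$\frac2r\Big[\mathbb 1\{i\in V\}(A^{-1}-I)+\mathbb 1\{i\in S\}(vI-A^{-1}PA^{-1})\Big]X_i.$$
Both matrices have Frobenius norm $\preceq1+\nu$, by Lemma A.1(i). So $|\nabla F|\preceq(1+\nu)/\sqrt n$, and $F-\mathbb EF\preceq1+\nu$ for all $(S,V)$ simultaneously. Finally, split each of $S$ and $S^c$ according to the sign of the error, and apply this bound to the four parts. ∎

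**Proof of Theorem 5.1.** The cut-off is $k+\sqrt{2k}\,(\Phi^{-1}(1-\beta)+o(1))$.

If $\kappa<\infty$, then $c=0$ and $1+\nu=o(\sqrt k)$. By Proposition 3.3(i) and Lemma A.1(iv), $U(\hat S)=k(\omega-1)+o_P(\sqrt k)$ and $k(1-\omega)^2=O(1)$. Proposition 5.1 then gives
$$\frac1n\sum_i\Big|\frac{\omega D_i^2(\hat S)-k}{\sqrt{2k}}-\zeta_i-\frac\kappa{\sqrt2\,\gamma}\mathbb 1\{i\notin S_0\}\Big|=o_P(1).$$
So the empirical law of the standardized distances tends to that of $Z+\kappa(\sqrt2\gamma)^{-1}\mathbb 1\{Z>z_\gamma\}$, where $Z$ is standard normal. This gives the formula.

For every $\kappa$, Proposition 5.1 shows that with high probability, for all $|S|\ge\gamma_0n$,
$$\frac1n\sum_i\Big|D_i^2(S)-k-\mathbb 1\{i\notin S\}\frac{k^2}{|S|-k}\Big|\le K\sqrt k. \tag{A.8}$$
If $\kappa=\infty$, then $k^2/(h-k)\gg\sqrt k$, while $\omega=1+O(k^{-1/2})$. The second claim follows. ∎

**Proof of Corollary 5.1.** We have $\sum_{S^+}D_i^2(S)\le\sum_{S_0}D_i^2(S)$. If $\kappa=0$, Proposition 5.1 turns this into $U(S^+)-U(S_0)=o_P(\sqrt k)$, uniformly in $S$, and Lemma A.1(iii) applies.

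If $\kappa=\infty$, pair the indices that leave $S$ with those that enter it. Each pair contributes at least $k^2/(h-k)$ to the sum in (A.8). So there are at most $Kn^2/k^{3/2}=o(n)$ pairs. ∎

### A.5. Proofs for the maximum bias (Section 6)

We work on the event of high probability on which $\Omega\le K$, (A.8) and Proposition 3.2 hold. Write $G=G_m$ and $L(S)=\log\det W_S$.

**Lemma A.2.**

(i) *Every subsample $S$ of size $h$ has a subset $S_1$ of size $h-m$ with $L(S_1)\le L(S)-G$.*

(ii) *Let $|J|=m$, and let $S_1\subset J^c$ have size $h-j$, where $0\le j\le m$. Then there is $S_2$ of size $h$ with $S_1\subset S_2\subset J^c$ and $L(S_2)\le L(S_1)+(1+o(1))G_j$. The $o(1)$ is uniform.*

**Proof.** Removing $i$ from a set $S$ of size $r+1$ multiplies $\det W_S$ by $1-D_i^2(S)/r$. The average of $D_i^2(S)$ over $S$ is exactly $k$, so some $i$ gives a factor at most $(r-k)/r$. Iterating proves (i).

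Adding $i$ to a set $S$ of size $r<h$ multiplies $\det W_S$ by $1+D_i^2(S)/(r+1)$. At least $(1-\gamma-\varepsilon)n$ indices lie outside $S\cup J$. By (A.8), one of them has $D_i^2(S)\le kr/(r-k)+K\sqrt k$. The logarithm of the factor is then at most $(1+o(1))\log(r/(r-k))$. Iterating proves (ii). ∎

**Proof of Theorem 6.1.** *Upper bounds.* Let $J$ index the replaced points. Suppose that a minimizing subsample consists of $j$ of them and a set $S_1\subset J^c$. Then $W^*=hC^*$ satisfies
$$W^*=W_{S_1}+P,\qquad P\ge\frac{h(h-j)}j\,(T^*-T_{S_1})(T^*-T_{S_1})', \tag{A.9}$$
where $P=0$ and $T^*=T_{S_1}$ if $j=0$. The set $S_2$ of Lemma A.2(ii) is a competitor in the contaminated sample. Hence
$$\log\Big(1+\frac{\|P\|}{Kn}\Big)\le\log\det W^*-L(S_1)\le(1+o(1))G.$$
Since $m/h\asymp G/k$, it follows that
$$\|C^*\|\le Ke^{(1+o(1))G},\qquad\|T^*-T_{S_1}\|^2\le\frac{KG}k\,e^{(1+o(1))G}. \tag{A.10}$$
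Together with $\|T_{S_1}\|\le K$, this gives both upper bounds.

*Lower bounds.* Fix $\eta\in(0,1)$. Choose $J$ disjoint from $\hat S$, and move these $m$ observations to a point $y$ with
$$\|y\|^2=(h/m)\,e^{(1-\eta)G}.$$
Then $\|y\|\to\infty$. A subsample made of $j$ copies of $y$ and a set $S_1\subset J^c$ has log-determinant
$$L(S_1)+\log\Big(1+\frac{j(h-j)}h\,(y-T_{S_1})'W_{S_1}^{-1}(y-T_{S_1})\Big). \tag{A.11}$$
Put $t=j/m$. The second term inside the logarithm lies between $te^{(1-\eta)G}/K$ and $Kte^{(1-\eta)G}$. By Lemma A.2(i) applied to $\hat S$, some subsample with $t=1$ makes (A.11) at most $L(\hat S)-\eta G+K$.

On the other hand, $G_j\le tG$, so Lemma A.2(ii) gives $L(S_1)\ge L(\hat S)-tG-o(G)$ for every $S_1$. Since $\log(1+ta)\ge t\log(1+a)$ for $a\ge0$, (A.11) is always at least $L(\hat S)-t\eta G-o(G)$.

Every minimizer therefore has $t\ge1/2$ for large $n$. Consequently,
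$$\|C^*\|\ge\frac{e^{(1-\eta)G}}K,\qquad\|T^*\|\ge\frac{m\|y\|}{2h}-K\ge\Big(\frac{e^{(1-\eta)G}}{Kk}\Big)^{1/2}-K.$$
Letting $\eta\downarrow0$ completes the proof. ∎

**Proof of Theorem 6.2.** We always have $G\ge m\log(h/(h-k))$, so (ii) follows from Theorem 6.1.

In case (i), $m=o(n)$ and $G\le(1-\eta+o(1))\log k$. The derivation of (A.10) did not use $G\to\infty$, so $\|T^*-T_{S_1}\|\to0$ uniformly.

Complete $\hat S\setminus J$ by Lemma A.2(ii). Since deleting observations decreases $W_S$, this competitor shows that $\log\det W^*\le L(\hat S)+2G$. By (A.9), the completion $S_2$ of $S_1$ satisfies
$$L(S_2)\le L(S_1)+2G\le\log\det W^*+2G\le L(\hat S)+4G.$$
By (3.1), $S_2\in\mathcal N(5\ell)$. Proposition 3.2 gives $\|T_{S_2}\|=\sqrt{k/h}+o(1)$ uniformly. Finally, $\|T_{S_2}-T_{S_1}\|\le K\sqrt{m/n}\to0$. ∎
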